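\documentclass[leqno,12pt]{amsart}
\usepackage[left=2.1cm,right=2.1cm,top=2.9cm,bottom=2.9cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{cite}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}
\title[Extinction profile for fractional very fast diffusion]{Fractional very fast diffusion equations near extinction: anomalous self-similarity and asymptotic behaviour}
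\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the extinction profile for the equation $\partial_tu+(-\Delta)^{\frac\sigma2}u^m=0$ in $\R^N$, $0<\sigma<\min\{2,N\}$, in the whole range $\frac{N-\sigma}{N+\sigma}<m<\frac{N-\sigma}{N}$.

We construct a self-similar solution of the second kind, with finite mass, that vanishes in finite time. Its exponents are unique, and so is its profile up to scaling. We then prove that every nontrivial nonnegative solution with initial datum in the critical space $L^{p^*}$, $p^*=\frac N\sigma(1-m)$, approaches a rescaling of this solution at the extinction time. The convergence holds in relative error, uniformly in $\R^N$, with a power rate. No symmetry is assumed.

In place of the phase plane and the intersection comparison used for $\sigma=2$, we introduce a two-point maximum principle for the time lag between the Riesz potentials of two solutions.
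\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

We describe the way in which nonnegative solutions to the nonlocal Cauchy problem
\begin{equation}\label{eq:main}
\begin{cases}
\partial_tu+(-\Delta)^{\frac\sigma2}u^m=0,&x\in\R^N,\ t>0,\\
u(x,0)=u_0(x),&x\in\R^N,
\end{cases}
\end{equation}
disappear. Here $0<\sigma<2$, $N>\sigma$, and $m$ lies in the upper part of the very fast range,
\begin{equation}\label{eq:range}
m_s:=\frac{N-\sigma}{N+\sigma}<m<m_c:=\frac{N-\sigma}{N}.
\end{equation}

For $m<m_c$, solutions with data in $L^{p^*}(\R^N)$, $p^*:=\frac N\sigma(1-m)$, vanish identically after a finite time $T$; see~\cite{PQRV,BV}. Extinction in the Marcinkiewicz space $\mathcal M^{p^*}(\R^N)$ is studied in~\cite{VV}, and in the recent paper~\cite{BPQ} of Boudaoud, de Pablo and Quir\'os, which is our starting point. That paper proves uniqueness of very weak solutions in weighted spaces. It then obtains the smoothing properties of~\eqref{eq:main} in $L^p$ and $\mathcal M^p$, $p\ne p^*$, from self-similar solutions whose exponents are dictated by scaling. At $p=p^*$ scaling selects no exponent. The model solution available there,
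\begin{equation}\label{eq:singular}
c\,(T-t)^{\frac1{1-m}}|x|^{-\frac\sigma{1-m}},
\end{equation}
does not belong to $L^{p^*}$, and does not describe solutions in this space.

\noindent\textsc{The anomalous self-similar solution. } The first question is whether a better model exists.
\begin{quote}\centering
\emph{Is there a bounded and integrable self-similar solution that vanishes in finite time?}
\end{quote}
Such a solution has the form
\begin{equation}\label{eq:U}
U(x,t)=(T-t)^\alpha F\big((T-t)^\beta x\big),\qquad \alpha=\frac{1+\sigma\beta}{1-m}.
\end{equation}
Mass is not conserved, so there is no second relation between $\alpha$ and $\beta$. The exponent $\beta$ is a nonlinear eigenvalue, to be found together with $F$. One speaks of self-similarity of the second kind, or of anomalous exponents. We prove in Theorem~\ref{thm:profile} that the answer is yes throughout~\eqref{eq:range}. The profile is radial, it decays like $|x|^{-\frac{N-\sigma}m}$, and
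\begin{equation}\label{eq:beta}
\frac{m-m_s}{2m_s}\le\beta\le\frac{m}{N(m_c-m)}.
\end{equation}
Scaling produces a family $U_\lambda(x,t)=\lambda^{\frac\sigma{1-m}}U(\lambda x,t)$, $\lambda>0$, with the same extinction time.

\noindent\textsc{Behaviour near extinction. } The main question is the relevance of this family.
\begin{quote}\centering
\emph{Do all solutions with data in $L^{p^*}$ vanish like one of the functions $U_\lambda$?}
\end{quote}
They do. Our main result, Theorem~\ref{thm:main}, states that for every nontrivial $0\le u_0\in L^{p^*}(\R^N)$ there are $\lambda,\delta,C>0$ such that
\begin{equation}\label{eq:convergence}
\sup_{x\in\R^N}\left|\frac{u(x,t)}{U_\lambda(x,t)}-1\right|\le C(T-t)^\delta\qquad\text{for $t<T$ close to $T$}.
\end{equation}
This yields the uniqueness of $\beta$, the uniqueness of $F$ up to scaling, and the exact extinction rate of every Lebesgue norm; see Corollary~\ref{cor:unique}. In view of~\eqref{eq:singular}, the space $L^{p^*}$ cannot be replaced by $\mathcal M^{p^*}$. The statement also fails for $m\le m_s$; see Remark~\ref{rem:range}. A short preliminary step, Proposition~\ref{prop:critical}, shows that $L^{p^*}$ solutions become at once bounded and integrable, a point left open in~\cite[Remark~4]{BPQ}.

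\noindent\textsc{Precedents. } For $\sigma=2$ the anomalous solutions were found by King~\cite{King}, and their existence and uniqueness were proved by Peletier and Zhang~\cite{PZ}. Galaktionov and Peletier~\cite{GP} showed that they attract radial solutions. The conformally invariant case $m=m_s$, where $\beta=0$ and the profile is explicit, was treated without symmetry by del Pino and S\'aez~\cite{dPS}. An account of this theory is given in~\cite{Vbook}. For $\sigma<2$, Jin and Xiong~\cite{JX} obtained the extinction profile when $m=m_s$, through the fractional Yamabe flow on the sphere. As far as we know, for $\sigma<2$ and $m\neq m_s$ neither the existence of the profile nor the convergence was known, even for radial solutions.
\renewcommand{\arraystretch}{1.6}
\[
\begin{array}{c|c|c|c}
0<\sigma<2&0<m<m_s&m=m_s&m_s<m<m_c\\ \hline
\text{profile}&\text{open}&\text{explicit}&\text{Theorem~\ref{thm:profile}}\\ \hline
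\text{convergence}&\text{open}&\text{\cite{JX}}&\text{Theorem~\ref{thm:main}}\\ \hline
\end{array}
\]

\medskip

\noindent\textsc{The method. } The proofs for $\sigma=2$, $m\ne m_s$, rely on ordinary differential equations and on other one-dimensional tools, such as counting intersections. These are not at our disposal. We work with the potential $V=(-\Delta)^{-\frac\sigma2}u$, which decreases in time. Given a radial reference solution $\bar u$ with potential $\overline V$, define $t'(x,t)$ by $V(x,t)=\overline V(x,t')$. The basic observation is that \emph{monotonicity of $t'$ with respect to $|x|$ is preserved by the flow}, provided $\bar u$ decreases and $|x|^{N+\sigma}\bar u$ increases with $|x|$. The latter condition is compatible with the tail $|x|^{-\frac{N-\sigma}m}$ exactly when $m\ge m_s$. We obtain in this way an order between orbits that does not see time translations, and for which the family $U_\lambda$ behaves like a stable travelling front.

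Several ingredients are borrowed. The use of potentials goes back to Pierre~\cite{Pierre}. Reflection arguments for the conformal case are due to Ye~\cite{Ye}; see also~\cite{dPS,JX}. Ours takes the form of a propagated modulus of continuity, as in~\cite{KNV}. At the linearized level, the above order property is the stochastic monotonicity, in the sense of~\cite{Daley}, of a radial jump process. The way we exploit it is modelled on the sliding method~\cite{BN} and on the theory of bistable fronts of Fife and McLeod~\cite{FM} and Chen~\cite{Chen}.

\subsection*{Organization of the paper.} Section~\ref{sec:prelim} collects known facts and reduces the problem to solutions with fast decay. In Section~\ref{sec:reflection} we show that they become almost radial. Section~\ref{sec:kernel} contains the kernel estimates behind the two-point maximum principle. The self-similar solution is constructed in Section~\ref{sec:profile}, and convergence is proved in Section~\ref{sec:convergence}. An explicit computation is left to the appendix.

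%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:prelim}

We list here the results that we take from the literature, and derive the first properties of the potential of a solution.

\noindent\emph{Notations. } We write $L=(-\Delta)^{\frac\sigma2}$, $I=(-\Delta)^{-\frac\sigma2}$, $D=x\cdot\nabla$, $\jp x=(1+|x|^2)^{\frac12}$, and $r\vee r'=\max\{r,r'\}$. Radial functions are also regarded as functions of $r=|x|$. Positive constants $c,C$ may vary, and $g\sim h$ means $ch\le g\le Ch$. We put
\[
\nu=N-\sigma,\qquad a=\frac{m\sigma}{1-m},\qquad\theta=m(N+\sigma)-\nu,\qquad\kappa=\frac14\Big(\frac\nu m-N\Big).
\]
Condition~\eqref{eq:range} gives $0<a<\nu$, $0<\theta<2$ and $0<4\kappa<\sigma$. For a solution $u$ with extinction time $T$ we set
\[
v=u^m,\qquad V=Iu,\qquad\tau=-\log(T-t).
\]
Finally, $\cC$ is the class of continuous radial functions $g\ge0$ on $\R^N$ such that $g$ is nonincreasing and $r^\nu g$ is nondecreasing in $r$. If $0\not\equiv g\in\cC$, then $\log g$ is a Lipschitz function of $\log r$.

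\subsection*{The operator.} Let $h$ be bounded. If $Lh$ is bounded, then $h$ is H\"older continuous with any exponent less than $\min\{1,\sigma\}$. If $Lh$ is locally H\"older continuous, then at every point
\[
Lh(x)=\mathrm{P.V.}\int_{\R^N}K(x-y)\big(h(x)-h(y)\big)\,dy,\qquad K(x)=C_{N,\sigma}|x|^{-N-\sigma};
\]
see~\cite{Silvestre}. If the integrand has a sign near $x$, the integral converges absolutely. We will use the classical formulas $L\jp x^{-\nu}=c\jp x^{-N-\sigma}$ and
\begin{equation}\label{eq:powers}
L|x|^{-z}=c_z|x|^{-z-\sigma}\quad(x\ne0),\qquad c_z=2^\sigma\frac{\Gamma(\frac{N-z}2)\Gamma(\frac{z+\sigma}2)}{\Gamma(\frac{\nu-z}2)\Gamma(\frac z2)};
\end{equation}
see~\cite{DKK,Landkof}. Note that $c_z>0$ for $0<z<\nu$, and $c_z<0$ for $\nu<z<N$.

\subsection*{Solutions.} Let $0\le u_0\in L^1(\R^N)\cap L^\infty(\R^N)$ be nontrivial. By~\cite{PQRV}, problem~\eqref{eq:main} has a unique strong solution. It is bounded, and it is the $L^1$ limit, as $h\to0$, of the implicit scheme $u_{j+1}+hLu_{j+1}^m=u_j$, whose iterates are nonnegative, bounded and integrable. Solutions are ordered like their data and contract in $L^1$. They vanish at a time
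\begin{equation}\label{eq:T}
T\le C\|u_0\|_{p^*}^{1-m},
\end{equation}
see also~\cite{BV}, and are positive and H\"older continuous in $\R^N\times(0,T)$. In this set they are classical: $\partial_tu$ and $Lu^m$ are locally H\"older continuous~\cite{VPQR}. Moreover, by~\cite{BC},
\begin{equation}\label{eq:BC}
t\mapsto t^{-\frac1{1-m}}u(x,t)\quad\text{is nonincreasing.}
\end{equation}
For $0\le u_0\in L^{p^*}(\R^N)$ there is a unique very weak $L^{p^*}$ solution. It is the increasing limit of the strong solutions whose data increase to $u_0$; see~\cite[Theorems~3.3 and~4.1]{BPQ} and~\cite{BV}.

\subsection*{Potentials.} If $u$ is as above, with $u_0\in L^1\cap L^\infty$, the function $V(t_2)-V(t_1)+\int_{t_1}^{t_2}v\,dt$ is annihilated by $L$ and lies in $L^q$ for all large $q$. Hence it is zero, and
\begin{equation}\label{eq:V}
\partial_tV=-v=-(LV)^m,\qquad V(t)=\int_t^Tv(t')\,dt'.
\end{equation}

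\begin{definition}
A \emph{regular solution} is a nontrivial strong solution such that $0\le u(x,t)\le C\jp x^{-\frac\nu m}$ for all $x$ and all $t\ge0$.
\end{definition}

The next result, whose proof works for every $m\in(0,m_c)$, allows us to consider only regular solutions.

\begin{proposition}\label{prop:critical}
Let $u$ be the solution with initial datum $0\le u_0\in L^{p^*}(\R^N)$, and let $t_0>0$. Then $u(x,t)\le C\jp x^{-\frac\nu m}$ for $t\ge2t_0$. Thus $u(\cdot+2t_0)$ is either trivial or a regular solution.
\end{proposition}

\begin{proof}
Write $u_0=g+h$, where $g,h\ge0$, $g$ is bounded with compact support, and $C\|h\|_{p^*}^{1-m}\le t_0$, with $C$ as in~\eqref{eq:T}. Take $0\le h_n\in L^1\cap L^\infty$ increasing to $h$. Let $u_n$ and $\tilde u_n$ be the solutions with data $g+h_n$ and $h_n$. Then $u_n\ge\tilde u_n$ and $\tilde u_n(t_0)=0$, so that
\[
Iu_n(t_0)=Ig+Ih_n-\int_0^{t_0}u_n^m\le Ig+I\tilde u_n(t_0)=Ig\le C\jp x^{-\nu}.
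\]
For $t\ge2t_0$, \eqref{eq:BC} and~\eqref{eq:V} give $t\,u_n^m(t)\le C\int_{t/2}^tu_n^m\le CIu_n(t_0)$. Now let $n\to\infty$. The last assertion follows from the $L^1$ contraction.
\end{proof}

\begin{lemma}\label{lem:basic}
\textup{(i)} If two regular solutions satisfy $V_1(t_1)\le V_2(t_2)$, with $t_i<T_i$, then $T_1-t_1\le T_2-t_2$.

\noindent\textup{(ii)} For a regular solution there is a continuous function $V_\infty(t)>0$ such that, for large $\tau$,
\begin{equation}\label{eq:crude}
e^{-C\tau}\le\jp x^\nu V(x,t)\le C,\qquad\big||x|^\nu V(x,t)-V_\infty(t)\big|\le C|x|^{-2\kappa}.
\end{equation}
Moreover,
\begin{equation}\label{eq:R}
\cR(x,t):=(T-t)\frac{v(x,t)}{V(x,t)}\ge\Big(\frac tT\Big)^{\frac m{1-m}}.
\end{equation}
\end{lemma}

\begin{proof}
(i) Let $\eta>0$. At a first zero of $V_1(x,t_1+t)-V_2(x,t_2+t)-\eta(1+t)$ we would have $LV_1\ge LV_2$, and the time derivative would be negative by~\eqref{eq:V}. So there is no such zero, and the potentials remain ordered.

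(ii) We have $u\le C\jp x^{-N-4\kappa}$ and $2\kappa<1$. Splitting the integral $Iu(x)$ at $|y|=|x|/2$ gives the upper bound and the expansion, with $V_\infty=c\|u(t)\|_1$. Since $u$ is bounded, \eqref{eq:T} implies $\|u(t)\|_1\ge ce^{-N\tau/\sigma}$. By the tail bound, half of this mass lies in a ball of radius $e^{C\tau}$, and the lower bound follows. Finally, \eqref{eq:R} is a consequence of~\eqref{eq:BC} and~\eqref{eq:V}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reflection in spheres and asymptotic symmetry}\label{sec:reflection}

The equation is not conformally invariant for $m>m_s$, but the error made by a Kelvin transform has a favourable sign. We use this to prove that solutions spread at a power rate and become radial.

Let $B$ be an open ball with centre $x_0$ and radius $\lambda$. We denote by $y^*$ the inverse of $y$ with respect to $\partial B$, and put $k(y)=\lambda/|y-x_0|$. We also allow $B$ to be an open half-space; then $y^*$ is the mirror image of $y$ and $k=1$. The Kelvin transform $g^B(y)=k(y)^\nu g(y^*)$ satisfies $Lg^B(y)=k(y)^{N+\sigma}Lg(y^*)$; see~\cite{Landkof}. We measure the failure of the inequality $g\le g^B$ in $B$ by
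\[
\mu_B(g)=\sup_{y\in B}\big(k(y)^{-\frac\nu2}g(y)-k(y)^{\frac\nu2}g(y^*)\big).
\]
Given $x\ne y$ and $k\ge1$, the set $B(x,y,k)=\{z:|z-x|>k|z-y|\}$ is the only ball or half-space containing $y$ for which $y^*=x$ and $k(y)=k$. Its radius is $|x-y|/(k-k^{-1})$. It omits the origin if and only if $|x|\le k|y|$. Hence, for continuous $g\ge0$,
\begin{equation}\label{eq:classC}
g\in\cC\quad\Longleftrightarrow\quad\mu_B(g)\le0\ \text{ whenever }0\notin B.
\end{equation}

\begin{lemma}\label{lem:reflection}
Let $g\ge0$ be continuous and vanish at infinity, with $Lg$ locally H\"older continuous. If $\mu=\mu_B(g)>0$, the supremum is attained, and at any maximum point $y$,
\[
Lg(y)-k(y)^{N+\sigma}Lg(y^*)\ge c\,\mu\,k(y)^{\frac\nu2}\operatorname{dist}(y,\partial B)^{-\sigma},\qquad c=c(N,\sigma).
\]
\end{lemma}

\begin{proof}
The quantity to be maximized vanishes on $\partial B$. It is bounded above by $k^{-\nu/2}g$, which tends to zero at $x_0$, or at infinity if $B$ is a half-space. So it has a maximum point $y$. Put $H=g-g^B$ and $\phi=k^{\nu/2}$. Then $H^B=-H$, $\phi^B=\phi$, and $H\le\mu\phi$ in $B$ with equality at $y$. For $z\in B$ let $K^*(z)=k(z)^{N+\sigma}K(y-z^*)$. Since $|y-z^*|\ge k(z)|y-z|$, we have $K^*(z)\le K(y-z)$. Changing variables $z\mapsto z^*$ outside $B$,
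\[
L(H-\mu\phi)(y)=\int_B\big(K(y-z)-K^*(z)\big)(\mu\phi-H)\,dz+2\mu\int_BK^*\phi\,dz\ge2\mu\int_{B^c}K(y-z)\phi\,dz.
\]
Let $d=\operatorname{dist}(y,\partial B)$. If $k(y)\le2$, the last integral is at least $cd^{-\sigma}$, and $L\phi(y)\ge0$ by~\eqref{eq:powers}. If $k(y)>2$, then $|y-x_0|<d$, and $L\phi(y)\ge cd^{-\sigma}\phi(y)$ by~\eqref{eq:powers}.
\end{proof}

The first application concerns the solution from which we will extract the profile.

\begin{proposition}\label{prop:special}
The solution with initial datum $u_0=\jp x^{-\frac\nu m}$ is nonincreasing in time, and $v(t)\in\cC$ for all $t$.
\end{proposition}

\begin{proof}
It suffices to consider one step $w+hLw^m=g$ of the implicit scheme. Assume that $g$ is bounded and integrable, that $g$ and $Lg^m$ are H\"older continuous, that $Lg^m\ge0$ and that $g^m\in\cC$. All this holds for $g=u_0$. We show that $w\le g$ and that $w$ has the same properties.

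Since $Lw^m$ is bounded, $w$ is H\"older continuous, and then so is $Lw^m$. Being integrable, $w$ vanishes at infinity. At a positive maximum of $w^m-g^m$ we would have $0\le hLg^m\le hLw^m=g-w<0$. Thus $w\le g$ and $Lw^m\ge0$. Suppose that $\mu_B(w^m)>0$ for some $B\not\ni0$. At a maximum point $y$ we have $w(y)>k^{\nu/m}w(y^*)$, whereas $g(y)\le k^{\nu/m}g(y^*)$. Subtracting, and using $\frac\nu m\le N+\sigma$, we get $Lw^m(y)<k^{\nu/m}Lw^m(y^*)\le k^{N+\sigma}Lw^m(y^*)$. This contradicts Lemma~\ref{lem:reflection}, so $w^m\in\cC$ by~\eqref{eq:classC}.
\end{proof}

For a general solution, the potential belongs to $\cC$ up to a small error, and is almost constant in a large ball.

\begin{proposition}[Asymptotic symmetry]\label{prop:symmetry}
Let $u$ be a regular solution and $0<\beta_0<\frac\theta{2\nu}$. There are $\delta_0\in(0,1)$ and $C_0>\beta_0$ with the following property. Put $\varepsilon=e^{-\delta_0\tau}$, $R_-=e^{\beta_0\tau}$ and $R_+=e^{C_0\tau}$. Then, for large $\tau$ and all $|x|\le|y|$,
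\begin{equation}\label{eq:symmetry}
e^{-\varepsilon}\left(\frac{|x|\vee R_-}{|y|\vee R_-}\right)^\nu\le\frac{V(y,t)}{V(x,t)}\le e^{\varepsilon}\left(\frac{|x|\vee R_+}{|y|\vee R_+}\right)^\nu.
\end{equation}
\end{proposition}

\begin{proof}
The suprema considered below are locally Lipschitz in $t$ while they are positive. For almost every such $t$, their derivative is the time derivative at a maximum point.

\noindent\underline{Step 1: fixed spheres.} Let $y$ be a maximum point for $\mu(t)=\mu_B(V(t))>0$, and $k=k(y)$. By~\eqref{eq:V}, the inequality $\nu\le m(N+\sigma)$, concavity and Lemma~\ref{lem:reflection},
\[
\mu'=-k^{-\frac\nu2}\big(v(y)-k^\nu v(y^*)\big)\le-mk^{-\frac\nu2}u(y)^{m-1}\big(u(y)-k^{N+\sigma}u(y^*)\big)\le-\frac{c\,\jp y^{\sigma+4\kappa}}{\operatorname{dist}(y,\partial B)^{\sigma}}\,\mu.
\]
The distance is at most the radius of $B$, and at most $|y|$ if $0\notin B$. Therefore, for $t\ge T/2$,
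\begin{equation}\label{eq:muB}
\mu_B(V(t))\le
\begin{cases}
C\exp(-c\lambda^{-\sigma})&\text{if $B$ has radius $\lambda$},\\
C\exp(-cR^{4\kappa})&\text{if }B\cap B_R=\emptyset.
\end{cases}
\end{equation}

\noindent\underline{Step 2: growing spheres.} Fix $\beta_0<\beta_1<\beta_2<\frac\theta{2\nu}$. By~\eqref{eq:R} there is $t_0\in(T/2,T)$ such that $\theta\cR\ge2\nu\beta_2$ for $t\ge t_0$. Given $t_1\in(t_0,T)$, put $\lambda(t)=e^{\beta_1\tau_1+\beta_2(\tau-\tau_1)}$ and
\[
Q(x,y,t)=k^{-\frac\nu2}V(y,t)-k^{\frac\nu2}V(x,t),\qquad\text{where } k\ge1,\quad k-k^{-1}=\frac{|x-y|}{\lambda(t)}.
\]
Thus $\sup_{x,y}Q$ is the supremum of $\mu_B(V(t))$ over all balls of radius $\lambda(t)$. If it is positive, it is attained, because $V$ vanishes at infinity. At a maximum point, Lemma~\ref{lem:reflection} gives $u(y)\ge k^{N+\sigma}u(x)$, that is, $k^\nu v(x)\le k^{-\theta}v(y)$. We also have $k^\nu V(x)\le V(y)$ and $0\le-\partial_\tau\log k\le\beta_2(1-k^{-2})$. Hence
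\[
\partial_\tau Q\le k^{-\frac\nu2}V(y)\big(-(1-k^{-\theta})\cR(y)+\nu\beta_2(1-k^{-2})\big)\le0,
\]
since $1-k^{-\theta}\ge\frac\theta2(1-k^{-2})$. Now $\lambda(t_0)=Ce^{-(\beta_2-\beta_1)\tau_1}$, so~\eqref{eq:muB} shows that $\sup Q(t_1)$ is smaller than any power of $e^{-\tau_1}$. By~\eqref{eq:crude}, and since $k\le1+|x-y|/\lambda$, the oscillation of $\log V(t_1)$ in $\overline B_{R_-}$ is $O(e^{-(\beta_1-\beta_0)\tau_1})$.

\noindent\underline{Step 3: conclusion.} By~\eqref{eq:crude}, if $C_0$ is large the oscillation of $\log(|x|^\nu V)$ in $\{|x|\ge R_+\}$ is $O(e^{-\tau})$. Next let $x\ne y$ be any two points of the annulus $\{R_-\le|z|\le R_+\}$. Put $R=R_-^{1/2}$ and $k=1\vee\frac{|x|+R}{|y|-R}$. Then $B(x,y,k)$ does not meet $B_R$, and~\eqref{eq:muB} and~\eqref{eq:crude} give
\[
V(y,t)\le(1+C/R)\big(1\vee|x|/|y|\big)^\nu V(x,t).
\]
This proves~\eqref{eq:symmetry} when $x$ and $y$ lie in the same one of the three regions. The general case follows, with a smaller $\delta_0$, by inserting intermediate points on $\partial B_{R_-}$ and $\partial B_{R_+}$.
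\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Two-point estimates for the kernel}\label{sec:kernel}

In this section $F$ is any positive function with $F^m\in\cC$, and $0\le r_1<r_2$. Let $\overline K(r,\varrho)$ be the mean of $K(x-y)$ over $|y|=\varrho$, for $|x|=r$. We compare the two kernels
\[
J_i(y)=\frac{\overline K(r_i,|y|)}{F(r_i)},\quad i=1,2,\qquad\text{in the set}\quad\Omega=\{|y|<r_1\}\cup\{|y|>r_2\}.
\]

\begin{lemma}\label{lem:kernel}
Let $h=r_2-r_1$. With constants depending only on $N,\sigma,m$:

\noindent\textup{(i)} $J_1>J_2$ for $|y|<r_1$, and $J_1<J_2$ for $|y|>r_2$.

\noindent\textup{(ii)} $\displaystyle\int_{r_2<|y|<r_2+h}J_1\,dy\ge\frac{c\,h^{-\sigma}}{F(r_1)}$.

\noindent\textup{(iii)} If $\eta>0$ is small and $E_\eta=\{y\in\Omega:|J_1-J_2|\le\eta\,(J_1\vee J_2)\}$, then
\[
\int_{E_\eta}\Big(1\vee\frac{r_2}{|y|}\Big)^\nu(J_1\vee J_2)\,dy\le C\eta^{\frac\sigma2}\frac{h^{-\sigma}}{F(r_1)}.
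\]
\end{lemma}

\begin{proof}
The function $\overline K$ is symmetric, and for $r<\varrho$ we have $\overline K(r,\varrho)=c\varrho^{-N-\sigma}\mathsf k(r^2/\varrho^2)$, where $\mathsf k(z)={}_2F_1(\frac{N+\sigma}2,1+\frac\sigma2;\frac N2;z)$; see for instance~\cite{FV}. The $j$-th Taylor coefficient of $\mathsf k$ is positive and comparable to $(1+j)^\sigma$. Hence $\mathsf k'/\mathsf k\ge c_0/(1-z)$ in $[0,1)$ for some $c_0>0$. Write $\varrho=|y|$, and recall that $N+\sigma=\frac\nu m+\frac\theta m$. We obtain
\begin{align}
\frac{J_2}{J_1}&\ge\frac{F(r_1)}{F(r_2)}\left(1+\frac{r_2^2-r_1^2}{\varrho^2-r_2^2}\right)^{c_0}&&\text{if }\varrho>r_2,\label{eq:outer}\\
\frac{J_1}{J_2}&\ge\frac{r_2^{\nu/m}F(r_2)}{r_1^{\nu/m}F(r_1)}\Big(\frac{r_2}{r_1}\Big)^{\frac\theta m}\left(1+\frac{\varrho^2(r_2^2-r_1^2)}{r_2^2(r_1^2-\varrho^2)}\right)^{c_0}&&\text{if }\varrho<r_1.\label{eq:inner}
\end{align}
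Every factor on the right is at least one, and (i) follows. For (ii), note that if $|x|=r_1$ the shell contains a ball of diameter $h$ within distance $2h$ of $x$.

If $y\in E_\eta$, each factor in~\eqref{eq:outer}, or in~\eqref{eq:inner}, is at most $1+2\eta$. In the first case, writing $\varrho=r_2+jh$, we get $\frac1{j(j+2)}\le C\eta$. In the second case the middle factor gives $h\le C\eta r_1$, and then $h\le C\eta(r_1-\varrho)$, by the last factor if $\varrho\ge r_1/2$. In both cases
\[
|\varrho-r_2|\ge d:=c\eta^{-\frac12}h,\qquad J_1\vee J_2\le\frac{C\,\overline K(r_2,\varrho)}{F(r_1)}.
\]
Finally, for $|x|=r_2$ we have $\int_{|y-x|\ge d}(1\vee r_2/|y|)^\nu K(x-y)\,dy\le Cd^{-\sigma}$. Indeed, the ball $|y|<r_2/2$ contributes at most $Cr_2^{-\sigma}$, and only if $d\le2r_2$.
\end{proof}

To control pairs of distant points we use the barrier $\Psi(x)=\psi_0\jp x^{-\nu-\kappa}$, where $\psi_0>0$ is a small constant. We also set
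\[
\cN=\jp{r_1}^{\frac\nu m}\jp{r_2}^{-\nu}(r_2-r_1)^{-\sigma},\qquad\Theta=\jp{r_2}^{3\kappa}+\jp{r_2}^{-\nu}(r_2-r_1)^{-\sigma}.
\]
The sublevel sets of $\Theta$ are compact subsets of $\{0\le r_1<r_2<\infty\}$.

\begin{lemma}\label{lem:barrier}
Assume moreover that $F^m\sim\jp x^{-\nu}$.

\noindent\textup{(i)} $|L\Psi|/F\le C\jp r^{3\kappa}$ and $L\Psi/F\le C-c\jp r^{3\kappa}$.

\noindent\textup{(ii)} Given $c_1,C_1>0$, we have $C_1\jp{r_1}^{3\kappa}-c_1\jp{r_2}^{3\kappa}-c_1\cN\le C-c\,\Theta$.

\noindent\textup{(iii)} Let $g$ be radial and nondecreasing, with $g=0$ on $[r_1,r_2]$. If $\Theta\le M$ and $R>1$, then
\[
\cG(g):=\int_{\R^N}\min\{|g|,1\}\,|J_1-J_2|\,\jp y^{-\nu}\,dy\ge c(M,R)\min\{1,g(R)-g(1/R)\}.
\]
\end{lemma}

\begin{proof}
(i) By scaling and~\eqref{eq:powers}, $|x|^{N+\kappa}L\Psi(x)\to\psi_0c_{\nu+\kappa}<0$ at infinity, while $F\sim\jp x^{-N-4\kappa}$.

(ii) This is clear if $C_1\jp{r_1}^{3\kappa}\le\frac{c_1}2\jp{r_2}^{3\kappa}$. Otherwise $\jp{r_1}\sim\jp{r_2}$, so $\cN\ge c\jp{r_2}^{4\kappa}$ and $C_1\jp{r_1}^{3\kappa}\le\frac{c_1}2\cN+C$.

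(iii) By~\eqref{eq:outer} and~\eqref{eq:inner}, $|J_1-J_2|\ge c(M,R)$ in $\Omega\cap B_{2R}$. Moreover, $|g|\ge\frac12(g(R)-g(1/R))$ either in $B_{2R}\setminus B_R$ or in $B_{1/R}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The self-similar solution}\label{sec:profile}

This section is devoted to the existence of the profile.

\begin{theorem}[Anomalous self-similar solution]\label{thm:profile}
Assume~\eqref{eq:range}. There are an exponent $\beta$ satisfying~\eqref{eq:beta} and a H\"older continuous function $F$, with $F^m\in\cC$ and $F^m\sim\jp x^{-\nu}$, such that~\eqref{eq:U} is a regular solution. If $\Phi=IF$, $P=-D\Phi/\Phi$ and $\gamma=\alpha-\sigma\beta$, then
\begin{equation}\label{eq:profile}
F^m=(\gamma-\beta P)\Phi,\qquad\gamma-\beta\nu\ge1,
\end{equation}
and $P$ increases strictly from $0$ to $\nu$ as $r$ goes from $0$ to $\infty$.
\end{theorem}

We obtain $F$ as a limit of rescalings of the solution $u$ in Proposition~\ref{prop:special}. Until the proof of the theorem, $u$ is this solution, and
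\[
G=\frac Vv,\qquad P=-\frac{DV}V.
\]
By~\eqref{eq:V} we have $V(t)\in\cC$, $0\le P\le\nu$ and $0<G\le T-t$. Since $u(t)$ is radially nonincreasing and tends to $u_0$ monotonically, $u$ is continuous up to $t=0$. Since $|Du|\le\frac\nu mu$ almost everywhere, $DV=I(\sigma u+Du)$ is H\"older continuous in $x$, uniformly in $t$. Thus $G$ and $P$ are continuous in $\R^N\times[0,T)$.

\subsection*{The linearized equation.} Consider the time-dependent operator
\[
\cL f(x)=\frac m{u(x)}\,\mathrm{P.V.}\int_{\R^N}K(x-y)v(y)\big(f(y)-f(x)\big)\,dy=-\frac mu\big(L(vf)-fLv\big).
\]
Using $\partial_tv=-m\frac vuLv$ we find
\begin{equation}\label{eq:linearized}
(\partial_t-\cL)\frac\phi v=\frac{\partial_t\phi}v+m\frac{L\phi}u.
\end{equation}
In particular $(\partial_t-\cL)\frac1v=0$ and $(\partial_t-\cL)G=m-1$. Formally, we also have $(\partial_t-\cL)(PG)=-m\sigma$. To avoid differentiating $u$ in space, put $P_h=\frac1h\big(1-V(e^hx,t)/V(x,t)\big)\in[0,\nu]$. With $q=u(e^hx,t)/u(x,t)\in[e^{-h\nu/m},1]$, formula~\eqref{eq:linearized} gives
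\[
(\partial_t-\cL)(P_hG)=\frac{m-1+q^m-me^{\sigma h}q}h=-m\sigma+O(h),
\]
uniformly in $x$ and $t$. The proofs of Lemmas~\ref{lem:monotone} and~\ref{lem:decay} are to be read with $P_h$ in place of $P$. Their contact points lie in a compact set independent of $h$, where $P_h\to P$ uniformly, and each contradiction is reached with a margin independent of $h$. So $h$ is chosen last, and we drop it from the notation.

\begin{lemma}\label{lem:twopoint}
Fix $t\in(0,T)$. Let $f_1\le f_2$ be radial, with $vf_i$ bounded and $\cL f_i$ defined everywhere. Suppose that $f_1(r)-f_2(r')$ attains a maximum $\omega>0$ over $r\le r'$ at $(r_1,r_2)$. Then $r_1<r_2$, the nondecreasing function $g(r)=\inf_{r'\ge r}f_2(r')-f_2(r_2)$ vanishes on $[r_1,r_2]$, and
\begin{equation}\label{eq:sandwich}
f_1-f_1(r_1)\le g\le f_2-f_2(r_2).
\end{equation}
With the kernels $J_i$ associated to $F=u(t)$,
\[
\cL f_1(r_1)-\cL f_2(r_2)\le-m\omega\int v\min\{J_1,J_2\}-m\int v\,|g|\,|J_1-J_2|.
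\]
\end{lemma}

\begin{proof}
We have $r_1\ne r_2$ because $f_1\le f_2$. The second inequality in~\eqref{eq:sandwich} is trivial, and the first one follows from $f_2(r')\ge f_1(r)-\omega$. They give $0\le g(r_1)\le g(r_2)\le0$. Write $f_1-f_1(r_1)=g-e_1$ and $f_2-f_2(r_2)=g+e_2$. Then $e_i\ge0$, $e_1+e_2\ge\omega$, and
\[
\cL f_1(r_1)-\cL f_2(r_2)=m\int vg\,(J_1-J_2)-m\int v\,(e_1J_1+e_2J_2).
\]
All the integrals converge absolutely, since $g\le0$ near $r_1$ and $g\ge0$ near $r_2$. We conclude by Lemma~\ref{lem:kernel}(i).
\end{proof}

\begin{lemma}\label{lem:monotone}
The functions $PG$, $(P-\nu)G$ and $P$ are nondecreasing in $r$ for every $t\in[0,T)$.
\end{lemma}

\begin{proof}
Let $f$ be one of the first two. It is nondecreasing at $t=0$; see the appendix. We claim that, for each $\eta>0$,
\[
f(r,t)-f(r',t)-\frac\eta{v(r',t)}<\eta(1+t)\qquad\text{for }r\le r'.
\]
This holds for $t=0$, and for large $r'$ because $f$ is bounded. At a first point of equality we would get $\eta\le\cL f(r_1)-\cL(f+\eta/v)(r_2)$, against Lemma~\ref{lem:twopoint}. Letting $\eta\to0$, $f$ is nondecreasing. So is $P=\nu PG/\big(PG+(\nu-P)G\big)$.
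\end{proof}

\subsection*{Two-sided bounds.} We show next that $u$ has a single length scale at each time. What has to be excluded is that it resembles~\eqref{eq:singular} over a long range of scales.

\begin{proposition}\label{prop:bounds}
Define $\ell(t)$ by $V(0,t)=(T-t)^{\frac1{1-m}}\ell^{-a}$. For $T/2\le t<T$,
\[
V\sim(T-t)^{\frac1{1-m}}\ell^{-a}\jp{x/\ell}^{-\nu},\qquad G\sim T-t,\qquad|\partial_\tau\log\ell|\le C.
\]
\end{proposition}

\begin{proof}
Let $\rho=\log r$ and $W(\rho,\tau)=c_*(T-t)^{-\frac1{1-m}}r^aV$. For a suitable $c_*>0$, \eqref{eq:V} and~\eqref{eq:powers} give
\begin{equation}\label{eq:W}
(1-m)\partial_\tau W=W-(W-\cA W)^m,
\end{equation}
where, $\mathbf e$ being a unit vector,
\[
\cA W(\rho)=\frac1{c_a}\,\mathrm{P.V.}\int_{\R^N}K(\mathbf e-y)|y|^{-a}\big(W(\rho+\log|y|)-W(\rho)\big)\,dy.
\]
The operator $\cA$ generates a L\'evy process on $\R$ whose jump measure has exponentially decaying tails. The function $W$ tends to zero as $\rho\to\pm\infty$, locally uniformly in $\tau$. It is log-concave in $\rho$, because $\partial_\rho\log W=a-P$. Let $\rho_0=\log r_0$ be a maximum point. Then $W(\rho_0,\tau)\ge1$. Otherwise $\max W$, which is a subsolution of $(1-m)y'=y-y^m$, would vanish at a finite value of $\tau$.

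\noindent\underline{Step 1: a bound for the means.} We argue as in~\cite{HP}. Let $\chi_\eta(\rho)=\frac\eta\pi\operatorname{sech}(\eta\rho)$, which has integral one. For small $\eta$ we have $|\cA\chi_\eta|\le C\eta\chi_\eta$. By Jensen's inequality, $y=(W*\chi_\eta)^{1-m}$ satisfies $\partial_\tau y\ge y-(1+C\eta)^m$. Moreover $e^{-\tau}y\to0$ as $\tau\to\infty$, since $r^aV$ is bounded and tends to zero. Hence
\begin{equation}\label{eq:mean}
W*\chi_\eta\le1+C\eta.
\end{equation}
As $|\partial_\rho\log W|\le\nu$, this implies $W\le C$.

\noindent\underline{Step 2: a wide level set does not grow.} Let $X_\tau$ be the process generated by $\frac m{1-m}\cA$, starting at $0$. By the central limit theorem there are $n>0$ and $\bar\rho\in\R$ such that
\begin{equation}\label{eq:clt}
e^n\,\mathbb P(X_n\ge\bar\rho+1)\ge2,\qquad e^n\,\mathbb P(X_n\le\bar\rho-1)\ge2.
\end{equation}
For a small $\delta>0$, let $d(\tau)$ be the length of the interval $\{W(\cdot,\tau)>1-\delta\}$. If $\max W\ge1+\delta^2$, log-concavity gives $W\ge1+\delta^2/2$ on an interval of length $c(\delta)d$. This contradicts~\eqref{eq:mean} if $\eta$ is small and then $d$ is large. So there is $d_0(\delta)$ such that $d\ge d_0$ implies $W\le1+\delta^2$.

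Assume that $d(\tau_0)\ge d_0$, and call $(\rho_-,\rho_+)$ the corresponding interval. Take $0\le\chi\le1$ smooth, vanishing on it and equal to one outside $(\rho_--1,\rho_++1)$, with derivatives bounded independently of $\rho_\pm$. For $0\le\tau'\le n$ put
\[
z(\rho,\tau')=e^{\tau'}\,\mathbb E\chi(\rho+X_{\tau'}),\qquad\overline W=1-\delta z+M\delta^2e^{2\tau'},\qquad 2\le M\le1/\delta.
\]
The function $z$ solves $\partial_{\tau'}z=z+\frac m{1-m}\cA z$, which is the linearization of~\eqref{eq:W} at $W=1$. Therefore, for small $\delta$,
\[
\partial_{\tau'}\overline W-\frac{\overline W-(\overline W-\cA\overline W)^m}{1-m}\ge M\delta^2-C(n)\delta^2.
\]
We fix $M>C(n)$, and then $\delta$ so small that also $\overline W\ge\frac12$ and $M\delta e^{2n}\le1$. Then $\overline W$ is a strict supersolution, and $W(\cdot,\tau_0)<\overline W(\cdot,0)$. There cannot be a first contact point, so $W(\cdot,\tau_0+n)\le\overline W(\cdot,n)$. By~\eqref{eq:clt}, outside $(\rho_--\bar\rho,\rho_+-\bar\rho)$ we have $z(\cdot,n)\ge2$, and hence $\overline W(\cdot,n)\le1-\delta$. Thus $d(\tau_0+n)\le d(\tau_0)$.

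\noindent\underline{Step 3: exponential decay.} At a time at which $d\le d_1$, log-concavity and $1\le\max W\le C$ give
\begin{equation}\label{eq:expdecay}
W\le Ce^{-c_1|\rho-\rho_0|},\qquad c_1=c_1(d_1)>0.
\end{equation}
Also, $W(\cdot,\tau+\tau')\le e^{\tau'/(1-m)}W(\cdot,\tau)$. So $d(\tau)\le d_1$ implies $d\le C(d_1)$ on $[\tau,\tau+n]$. Together with Step~2, this shows that $d$ is bounded. Hence~\eqref{eq:expdecay} holds at all times with the same constants.

\noindent\underline{Step 4: sharp decay.} Since $u$ is radially nonincreasing, $V\ge cr^\sigma u$. Thus $G\ge c(T-t)W^{1-m}$, and $G(r_0)\ge c(T-t)$. We have $P(r_0)=a$, so Lemma~\ref{lem:monotone} yields
\[
\nu G=PG+(\nu-P)G\ge\min\{a,\nu-a\}\,G(r_0).
\]
Therefore $G\sim T-t$. The function $\widehat V(x)=(T-t)^{-\frac1{1-m}}r_0^aV(r_0x,t)$ then satisfies
\[
\widehat V\le C\,I\big(\widehat V^{\frac1m}\big),\qquad\widehat V\le Cr^{-a}\min\{r^{c_1},r^{-c_1}\}.
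\]
Recall that $\frac am=a+\sigma$. Inserting the second bound in the first one replaces $c_1$ by $c_1/m$. This can be repeated at the origin until the exponent exceeds $a$, when $\widehat V$ becomes bounded, and at infinity until it exceeds $\nu-a$, when $\widehat V$ becomes $O(r^{-\nu})$. The borderline values are avoided by reducing $c_1$. So $\widehat V\le C\jp x^{-\nu}$. The opposite bound follows from $\widehat V\in\cC$ and $\widehat V(1)\ge c$. In particular $\ell\sim r_0$. The estimate for $\partial_\tau\log\ell$ follows from $\partial_\tau\log V=-(T-t)/G$.
\end{proof}

\subsection*{Sliding.} Self-similarity corresponds to $(kP-1)G$ being independent of $x$ for some $k\in\R$. We therefore put $f^k=(kP-1)G$ and, for $R>1$,
\[
\omega_k(t)=\sup_{r\le r'}\frac{f^k(r,t)-f^k(r',t)}{T-t},\qquad o_{k,R}(t)=\frac{f^k(R\ell,t)-f^k(\ell/R,t)}{T-t}.
\]
Both quantities are Lipschitz in $k$, uniformly in $t$.

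\begin{lemma}\label{lem:decay}
For each $R>1$ there is $\eta_R>0$ with the following property. If $t_0\in(T/2,T)$, $\omega_k(t_0)<\eta_R$ and $o_{k,R}\ge1/R$ on $[t_0,T)$, then $\omega_k(t)\to0$ as $t\to T$.
\end{lemma}

\begin{proof}
Let $A=2\eta_Re^{-(\tau-\tau_0)}$ and $\widetilde\Psi(x,t)=(T-t)^{\frac1{1-m}}\ell^{-a}\Psi(x/\ell)$, with $\psi_0$ so small that $\widetilde\Psi/v\le(T-t)/4$. Fix $t_1<T$ and a small $\eta>0$, and put $f_1=f^k-A\widetilde\Psi/v$, $f_2=f_1+\eta/v$. We claim that
\[
f_1(r,t)-f_2(r',t)<A\,(T-t)\qquad\text{for }r\le r',\ t_0\le t\le t_1.
\]
Letting $\eta\to0$ and $t_1\to T$, the claim gives $\omega_k\le2A$, and the lemma follows.

The claim holds at $t_0$, and for large $r'$. At a first point of equality,
\[
-2A\le\partial_tf_1(r_1)-\partial_tf_2(r_2).
\]
Using the two scaling invariances of the equation, we may assume that $T-t=\ell=1$ at that time. By Proposition~\ref{prop:bounds}, Section~\ref{sec:kernel} applies to $F=u(t)$ with uniform constants. By~\eqref{eq:linearized}, $(\partial_t-\cL)f_i=\text{const}-mAL\Psi/u+O(A)$, with the same constant for $i=1,2$. Lemmas~\ref{lem:twopoint}, \ref{lem:kernel}(ii) and~\ref{lem:barrier}(i)--(ii) now give
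\[
0\le A\big(C\jp{r_1}^{3\kappa}-c\jp{r_2}^{3\kappa}-c\,\cN\big)-c\,\cG(g)\le A(C-c\,\Theta)-c\,\cG(g).
\]
Hence $\Theta\le C$ and $\cG(g)\le CA$. But if $\eta$ is small, \eqref{eq:sandwich} gives
\[
g(R)-g(1/R)\ge f_1(R)-f_2(1/R)-A\ge1/R-2A.
\]
This contradicts Lemma~\ref{lem:barrier}(iii) if $\eta_R$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
The set of values of $k$ for which $\omega_k(t)\to0$ is closed. It contains $1/\nu$, by Lemma~\ref{lem:monotone}. It is bounded below, since the pair $r=0$, $r'=r_0$ gives $\omega_k\ge c(1-ka)-1$ for $k<0$. Let $k_*$ be its minimum. For each integer $n\ge2$ we have $\liminf_{t\to T}o_{k_*,n}\le2/n$. Otherwise Lemma~\ref{lem:decay} would apply to some $k<k_*$. So there are times $t_n\to T$ at which $o_{k_*,n}\le3/n$ and $\omega_{k_*}\le1/n$. At these times, the oscillation of $f^{k_*}/(T-t_n)$ on $[\ell/n,n\ell]$ is at most $5/n$.

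Let $F_n(x)=(T-t_n)^{-\frac1{1-m}}\ell^{a+\sigma}u(\ell x,t_n)$. Then $F_n^m\in\cC$, $LF_n^m\ge0$ and $F_n^m\sim IF_n\sim\jp x^{-\nu}$. Along a subsequence, $F_n\to F$ locally uniformly away from the origin. Moreover $IF_n\to\Phi=IF$ and $DIF_n\to D\Phi$ locally uniformly, and both limits are H\"older continuous. From now on $P=-D\Phi/\Phi$. This function is nondecreasing, and it goes from $0$ to $\nu$ because $\Phi\sim\jp x^{-\nu}$. By the previous paragraph, $(1-k_*P)\Phi/F^m$ is constant. Letting $r\to0$ we see that the constant is positive. Thus $F^m=(\gamma-\beta P)\Phi$ for some $\gamma,\beta\in\R$, with $\gamma-\beta P\sim1$. In particular $F$ is H\"older continuous, and $\gamma-\beta a>0$. Multiplying $F$ and $\Phi$ by a constant, we arrange that $\gamma-\beta a=\frac1{1-m}$.

With $\alpha=\gamma+\sigma\beta=\frac{1+\sigma\beta}{1-m}$, the function $(T-t)^\gamma\Phi((T-t)^\beta x)$ solves~\eqref{eq:V}, and it is the potential of~\eqref{eq:U}. So $U$ is a very weak solution. It is nonincreasing in time because $LF^m\ge0$, and by uniqueness it is a regular solution. Monotonicity in time and~\eqref{eq:V} give $\Phi\le F^m$, whence $\gamma-\beta\nu\ge1$. This is equivalent to the upper bound in~\eqref{eq:beta}. Proposition~\ref{prop:symmetry}, applied to $U$, shows that $\Phi(e^{(\beta_0-\beta)\tau})\to\Phi(0)$ for every $0<\beta_0<\frac\theta{2\nu}$. Hence $\beta\ge\frac\theta{2\nu}$, which is the lower bound.

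Finally, suppose that $P=P_0$ on an open interval, and take $r_1<r_2$ in it. On that interval $\Phi$ and $F^m$ are multiples of $r^{-P_0}$. The function $\phi=(P-P_0)\Phi$ satisfies $L\phi=-DF-(\sigma+P_0)F$, so $L\phi/F$ is constant there. On the other hand, $\phi$ vanishes on the interval, is nonpositive to its left and nonnegative to its right, and $\phi\not\equiv0$. By Lemma~\ref{lem:kernel}(i),
\[
\frac{L\phi}F(r_1)-\frac{L\phi}F(r_2)=\int\phi\,(J_2-J_1)>0,
\]
a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Behaviour near the extinction time}\label{sec:convergence}

We come to the main result. In this section $F,\Phi,P,\alpha,\beta,\gamma$ are those of Theorem~\ref{thm:profile}.

\begin{theorem}[Extinction profile]\label{thm:main}
Assume~\eqref{eq:range}. Let $0\le u_0\in L^{p^*}(\R^N)$ be nontrivial, let $u$ be the solution to~\eqref{eq:main}, and let $T$ be its extinction time. There are $\lambda,\delta,C>0$, depending on $u_0$, such that~\eqref{eq:convergence} holds.
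\end{theorem}

By Proposition~\ref{prop:critical} we may assume that $u$ is regular. We apply Proposition~\ref{prop:symmetry} with $\beta_0=\frac\theta{4\nu}$, and only consider times for which~\eqref{eq:crude} and~\eqref{eq:symmetry} hold and $\cR\ge\frac12$.

Let us record some properties of the profile. Since $\beta P=\gamma-F^m/\Phi$, with $\beta>0$ and $F^m,\Phi\in\cC$, the function $P$ is Lipschitz in $\log r$. The function
\[
\varphi=\frac P{\gamma-\beta P}
\]
is bounded, continuous and strictly increasing. Also, $\Phi(r)=\Phi(0)+O(r^\kappa)$ at the origin, and $r^\nu\Phi(r)=\Phi_\infty+O(r^{-2\kappa})$ at infinity, with $\Phi_\infty>0$.

\subsection*{The time function.} Given a sign $\iota=\pm1$, a small $A\ge0$, a number $b$ close to $\beta$ and $\xi\in\R$, we consider the family of \emph{leaves}
\[
Y_s(x)=e^{-\gamma s}\,(\Phi-\iota A\Psi)\big(e^{-bs-\xi}x\big),\qquad s\in\R.
\]
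Let $P_A=-D\log(\Phi-\iota A\Psi)=P+O(A)$. Then
\begin{equation}\label{eq:leaves}
-\partial_s\log Y_s(x)=\gamma-bP_A(e^{-bs-\xi}x)\in[\tfrac12,C],
\end{equation}
and this quantity is Lipschitz in $s$, uniformly in $x$. So there is a unique \emph{time function} $s(x,\tau)$ such that $V(x,t)=Y_{s(x,\tau)}(x)$. It satisfies $|\partial_\xi s|\le C$ and $|\partial_bs|\le C|s|$. We fix $\psi_0$ so small that $|\partial_As|\le\frac18$. The \emph{defect}
\[
\cD=\sup_{|x|\le|y|}\iota\big(s(x,\tau)-s(y,\tau)\big)
\]
vanishes if and only if $\iota s$ is radial and nondecreasing.

Suppose that $\cD=A>0$, and that the supremum is attained at a pair $(x_1,x_2)$. We \emph{normalize} by replacing $V$ with $e^{\gamma s(x_2)}V(e^{bs(x_2)+\xi}\,\cdot)$, and $u$ with the fractional Laplacian of this function. After this, $s(x_2)=0$, $s(x_1)=\iota A$ and $\xi=0$. In the normalized variables we put
\[
r_i=|x_i|,\qquad q_i=\frac{u(x_i)}{F(x_i)},\qquad g(y)=\inf_{|z|\ge|y|}\iota s(z).
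\]
The following is the nonlinear version of Lemma~\ref{lem:twopoint}. It requires no upper bound for $u$.

\begin{proposition}\label{prop:contact}
In this situation, assume that~\eqref{eq:symmetry} holds, before normalizing, with $\varepsilon\le A/4$. Then $r_1<r_2$, and $g$ is nondecreasing and vanishes on $[r_1,r_2]$. There are constants $c,C$, and for each $M$ a constant $A_M>0$, such that if $A\le A_M$, $|\mu|\le MA$ and $\iota\log(q_1/q_2)\ge\mu$, then
\[
\mu+cA\,\Theta+c\,\cG(g)\le CA.
\]
The constants $c,C$ do not depend on $M$.
\end{proposition}

\begin{proof}
Write $\varsigma=\iota s$. By~\eqref{eq:symmetry} and~\eqref{eq:leaves}, the oscillation of $\varsigma$ on each sphere $|y|=r$ is at most $A/2$. Hence $r_1<r_2$. Since $\cD=A$, we have $g\le\varsigma\le g+A$, and therefore $g=0$ on $[r_1,r_2]$.

Put $Z_s=\iota Y_{\iota s}$. This family decreases with $s$, and $\iota V=Z_\varsigma$. Define
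\[
H=Z_0-Z_g,\qquad H_1=Z_A-Z_{g+A},\qquad e_1=Z_\varsigma-Z_{g+A}\ge0,\qquad e_2=Z_g-Z_\varsigma\ge0.
\]
Since $\iota V$ coincides with $Z_A$ at $x_1$ and with $Z_0$ at $x_2$,
\begin{align*}
\iota u(x_1)&=LZ_A(x_1)+\int K(x_1-y)(H_1-e_1)\,dy,\\
\iota u(x_2)&=LZ_0(x_2)+\int K(x_2-y)(H+e_2)\,dy.
\end{align*}
The functions $H$ and $H_1$ are radial and have the sign of $g$. So $H_1\le0$ near $x_1$ and $H\ge0$ near $x_2$, and the four integrals converge separately. By hypothesis,
\[
0\le\iota\,(q_1-e^{\iota\mu}q_2)=T_1+T_2+T_3,
\]
where $T_1$, $T_2$ and $T_3$ collect the terms in $LZ$, $H$ and $e$, respectively.

\noindent\underline{The term $T_1$.} We have $LZ_0=\iota F-AL\Psi$ and $LZ_A(x)=e^{-\iota(\gamma+\sigma b)A}LZ_0(e^{-\iota bA}x)$. Recall that $\log F$ is Lipschitz in $\log r$, and take $A_M$ so small that $\mu^2\le A$. Lemma~\ref{lem:barrier}(i) gives
\[
T_1=\frac{LZ_A(x_1)}{F(r_1)}-e^{\iota\mu}\frac{LZ_0(x_2)}{F(r_2)}\le-\mu+A\big(C\jp{r_1}^{3\kappa}-c\jp{r_2}^{3\kappa}\big).
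\]

\noindent\underline{The term $T_2$.} Since $\log|\partial_sZ_s|$ is Lipschitz in $s$, we have $H_1=(1+O(A))H$. Put $\eta=C(1+M)A$ with $C$ large. By Lemma~\ref{lem:kernel}(i),
\begin{align*}
T_2=\int\big(J_1H_1-e^{\iota\mu}J_2H\big)&\le-\int|H|\Big(|J_1-J_2|-\frac\eta2\,(J_1\vee J_2)\Big)\\
&\le-\frac12\int|H|\,|J_1-J_2|+\eta\int_{E_\eta}|H|\,(J_1\vee J_2).
\end{align*}
By~\eqref{eq:leaves}, \eqref{eq:symmetry} and $V(x_2)\sim\jp{r_2}^{-\nu}$,
\[
c\min\{|g|,1\}\,\Phi\le|H|\le C(\Phi+V)\le C\jp{r_2}^{-\nu}\big(1\vee r_2/|y|\big)^\nu.
\]
Lemma~\ref{lem:kernel}(iii) then yields $T_2\le-c\,\cG(g)+C\eta^{1+\frac\sigma2}\cN$.

\noindent\underline{The term $T_3$.} In the shell $r_2<|y|<2r_2-r_1$ we have $V\sim\jp{r_2}^{-\nu}$, by~\eqref{eq:symmetry}. Take any sphere $|y|=r$ in this shell. One of the two functions $\varsigma-g$ and $g+A-\varsigma$ is at least $A/4$ on all of it. Hence one of $e_1$, $e_2$ is at least $cA\jp{r_2}^{-\nu}$ on all of it. By Lemma~\ref{lem:kernel}(i)--(ii), $T_3\le-cA\,\cN$.

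If $A_M$ is small, half of this last bound absorbs $C\eta^{1+\frac\sigma2}\cN$. We conclude by Lemma~\ref{lem:barrier}(ii).
\end{proof}

We now let the parameters vary. Let $A>0$ and $\xi$ be $C^1$ functions of $\tau\ge\tau_0$, and let $\Lambda\ge0$ be a constant. Assume that
\begin{equation}\label{eq:parameters}
4\varepsilon\le A,\qquad|A'|\le A,\qquad b=\beta+\iota\Lambda A.
\end{equation}

\begin{lemma}\label{lem:first}
Suppose that $\cD<A$ holds at $\tau_0$, but not at all later times. At the first time at which $\cD=A$, the supremum is attained at a pair $(x_1,x_2)$. Put
\[
\Xi=\iota\big(\xi'+b's(x_2)\big),\qquad\Delta=\varphi(r_2)-\varphi(r_1),
\]
where $s(x_2)$ is taken before normalizing. If $\Lambda\le M$, $-MA\le\Xi\le\frac1{1+M}$, and $A$ is small depending on $M$, then
\begin{equation}\label{eq:first}
\Big(\Lambda A+\frac{\min\{\Xi,MA\}}{\bar z}\Big)\Delta+cA\,\Theta+c\,\cG(g)\le CA
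\end{equation}
for some number $\bar z$ with $c\le\bar z\le C\sup_x\cR$. The constants $c,C$ do not depend on $M$.
\end{lemma}

\begin{proof}
By~\eqref{eq:crude} and the expansions of $\Phi$ and $\Psi$, on bounded time intervals we have
\[
\iota s(x,\tau)=\iota s(\infty,\tau)-c(\tau)|x|^{-\kappa}+O(|x|^{-2\kappa})\qquad\text{as }|x|\to\infty,
\]
with $c(\tau)>0$. So $s$ is continuous on the one-point compactification of $\R^N$, and $\cD$ is continuous in $\tau$. A positive supremum cannot be reached with $y=\infty$, because a large finite $y$ gives a greater value. Hence it is reached at a pair of finite points, and there
\begin{equation}\label{eq:touch}
\iota\big(\partial_\tau s(x_1)-\partial_\tau s(x_2)\big)\ge A'\ge-A.
\end{equation}

Differentiating $\log V=\log Y_s$ and using $\partial_\tau\log V=-\cR$, we get
\[
(\gamma-bP_A)\,\partial_\tau s=\cR+P_A\,(\xi'+b's)+O(A),
\]
with $P_A$ evaluated at $e^{-bs-\xi}x$. At $x_i$ we have $P_A=P(r_i)+O(A)$. The normalized potential at $x_i$ equals $\Phi(r_i)e^{O(A)}$. So, by~\eqref{eq:profile},
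\[
\cR(x_i)=z_0\,q_i^m\big(\gamma-\beta P(r_i)\big)e^{O(A)},
\]
where the factor $z_0>0$ comes from the normalization and is the same at both points. We may assume that $\Lambda^2A\le1$ and $(1+\Lambda)|\Xi|\le1$. Since $\cR\ge\frac12$, additive errors of size $O(A)$ can be absorbed in the exponential, and we obtain
\[
\partial_\tau s(x_i)=z_i+\iota\,\Xi\,\varphi(r_i),\qquad z_i=z_0\,q_i^m\exp\big(\iota\Lambda A\varphi(r_i)+O(A)\big)\sim\cR(x_i).
\]
Thus~\eqref{eq:touch} gives $\iota(z_1-z_2)\ge\Xi\Delta-A$. Write $z_1-z_2=\bar z\log(z_1/z_2)$, with $\bar z$ between $z_1$ and $z_2$. Then
\[
m\,\iota\log\frac{q_1}{q_2}\ge\Big(\Lambda A+\frac{\min\{\Xi,MA\}}{\bar z}\Big)\Delta-CA.
\]
The right-hand side is $O((1+M)A)$, and Proposition~\ref{prop:contact} gives~\eqref{eq:first}.
\end{proof}

On each sublevel set of $\Theta$, the quantity $\Delta$ has a positive minimum. We may therefore fix $\Lambda_0$ such that, with the constants in~\eqref{eq:first},
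\begin{equation}\label{eq:Lambda}
\Lambda_0\Delta+c\,\Theta>C\qquad\text{for all }0\le r_1<r_2.
\end{equation}

\subsection*{Trapping.} Let $s_\xi$ and $\cD_\pm(\xi,\tau)$ be the time function and the defects for $A=0$, $b=\beta$ and $\iota=\pm1$. For these parameters, $Y_{\tau+m\sigma\xi}$ is the potential of $U_\lambda(t)$, with $\lambda=e^{-(1+m\sigma\beta)\xi}$. The solutions $u$ and $U_\lambda$ vanish at the same time. So Lemma~\ref{lem:basic}(i) gives
\[
\inf_xs_\xi(x,\tau)\le\tau+m\sigma\xi\le\sup_xs_\xi(x,\tau).
\]
Since $|\partial_\xi s|\le C$, it follows that, for any $\xi$, $\xi_+$ and $\xi_-$,
\begin{equation}\label{eq:osc}
\sup_x|s_\xi(x,\tau)-\tau-m\sigma\xi|\le\cD_+(\xi_+,\tau)+\cD_-(\xi_-,\tau)+C\big(|\xi-\xi_+|+|\xi-\xi_-|\big).
\end{equation}

\begin{proposition}\label{prop:trapping}
There are $\xi_-<\xi_+$ such that $\cD_\pm(\xi_\pm,\tau)\to0$ as $\tau\to\infty$. Moreover, for large $\tau$ we have $|s_0-\tau|\le C$ and $\cR\le C$.
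\end{proposition}

\begin{proof}
We take $\Lambda=M=\Lambda_0$, $A=e^{-\delta_0\tau/2}$ and
\[
\xi(\tau)=\iota\Big(C_1\tau_0+\Lambda_0C_2\int_{\tau_0}^\tau\tau'A(\tau')\,d\tau'\Big).
\]
The constants $C_1$, $C_2$ and $\tau_0$ are large, and are chosen in this order. Clearly~\eqref{eq:parameters} holds.

Let us check that $\cD<A$ at $\tau_0$. We first drop the term $\iota A\Psi$ from the leaves, which changes $\cD$ by at most $A/4$. Each leaf is then a multiple of $\Phi(\cdot/l)$, with $l=e^{bs+\xi}$. Given $n>0$, consider the leaf with $\log l=\iota n\tau_0$. By~\eqref{eq:crude}, it satisfies
\[
\log\frac{Y_s}V=\iota\,\frac\gamma b\,(C_1-n)\tau_0+O\big((1+n)\tau_0\big)\qquad\text{in }\R^N.
\]
If $C_1$ is large in terms of $n$, this has the sign of $\iota$. So, for every $x$, the leaf $Y$ with $Y(x)=V(x)$ has $\iota\log l\ge n\tau_0$. Let $|y|\ge|x|$. Since $\Phi\in\cC$,
\begin{align*}
\frac{Y(y)}{Y(x)}&\ge\frac{\Phi(R_+/l)}{\Phi(0)}\left(\frac{|x|\vee R_+}{|y|\vee R_+}\right)^\nu&&\text{if }\iota=1,\\
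\frac{Y(y)}{Y(x)}&\le\big(1+Cl^{2\kappa}\big)\left(\frac{|x|\vee R_-}{|y|\vee R_-}\right)^\nu&&\text{if }\iota=-1.
\end{align*}
We fix $n$, independently of $\tau_0$, so large that both prefactors lie between $e^{-\varepsilon}$ and $e^\varepsilon$. Comparing with~\eqref{eq:symmetry}, we get $\iota\log(V(y)/Y(y))\le2\varepsilon$, and hence $\iota(s(x)-s(y))\le4\varepsilon$. Restoring the term $\iota A\Psi$, we obtain $\cD\le4\varepsilon+A/4<A$.

By~\eqref{eq:crude} and~\eqref{eq:leaves}, there is $C_2$ such that $|s|\le C_2\tau$ whenever $|\xi|\le(C_1+1)\tau$. This condition on $\xi$ holds for all $\tau\ge\tau_0$ if $\tau_0$ is large. At a first time with $\cD=A$ we would then have
\[
\Xi=\Lambda_0A\Big(C_2\tau-\frac{\delta_0}2s(x_2)\Big)\in\Big[0,\frac1{1+\Lambda_0}\Big],
\]
and~\eqref{eq:first} would contradict~\eqref{eq:Lambda}. Hence $\cD<A$ for all $\tau\ge\tau_0$.

Let $\xi_\pm$ be the limit of $\xi(\tau)$ for $\iota=\pm1$. Replacing $(A,b,\xi)$ by $(0,\beta,\xi_\pm)$ changes $s$ by $O(\tau A)$. Thus $\cD_\pm(\xi_\pm,\tau)\to0$. Now~\eqref{eq:osc} gives $|s_0-\tau|\le C$. In particular $V(2t-T)\le CV(t)$, and by~\eqref{eq:BC} and~\eqref{eq:V},
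\[
(T-t)\,v(t)\le C\int_{2t-T}^tv\le CV(t).\qedhere
\]
\end{proof}

\subsection*{Contraction.} It remains to close the gap between $\xi_-$ and $\xi_+$. The idea is that, at each time, the term $\cG(g)$ is large for at least one of the two signs, and the corresponding parameter can be moved inwards.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $w_0=(\xi_+-\xi_-)/2$. We will choose $M$ large, then $\delta\in(0,\delta_0)$ small, and finally $\tau_0$ large. Put
\[
w=w_0e^{-\delta(\tau-\tau_0)},\qquad A=\delta w,\qquad S(\xi,\tau)=s_\xi(2e^{\beta\tau}\mathbf e,\tau)-s_\xi(e^{\beta\tau}\mathbf e,\tau),
\]
where $\mathbf e$ is a unit vector. Let $\chi(z)=\max\{-1,\min\{z,1\}\}$, and let $\zeta$ solve
\[
\zeta'=-(M-1)A\,\chi\big(S(\zeta,\tau)/A\big),\qquad\zeta(\tau_0)=\frac{\xi_++\xi_-}2.
\]
For each sign we take $\Lambda=0$ and $\xi=\zeta+\iota w$. If $\tau_0$ is large, \eqref{eq:parameters} holds, and $\cD<A$ at $\tau_0$ by Proposition~\ref{prop:trapping}.

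We claim that $\cD<A$ for all $\tau\ge\tau_0$. Otherwise Lemma~\ref{lem:first} applies, for small $\delta$, with
\[
\Xi=-A-(M-1)A\,\chi\big(\iota S(\zeta,\tau)/A\big)\in[-MA,MA].
\]
Note that now $\bar z\le C$, with $C$ independent of $M$.

\noindent\underline{Case $\iota S(\zeta,\tau)\le-A$.} Here $\Xi=(M-2)A$. If $M$ is large, then $\Xi/\bar z\ge\Lambda_0A$, and~\eqref{eq:first} contradicts~\eqref{eq:Lambda}. This fixes $M$.

\noindent\underline{Case $\iota S(\zeta,\tau)>-A$.} In this case constants may depend on $M$, but not on $\delta$ or $\tau_0$. By~\eqref{eq:first}, $\Theta\le C$ and $\cG(g)\le CA$. Since $\int_{\tau_0}^\infty A\,d\tau=w_0$, the values $\zeta\pm w$ stay in a fixed bounded interval. For $\xi$ in that interval we have $|s_\xi-\tau|\le C$. So the normalized radii of the two points in the definition of $S$ lie in a fixed interval $[1/R,R]$.

We have $\partial_\xi s_\xi(x)=\varphi(e^{-\beta s_\xi-\xi}|x|)$. For those two points, the arguments of $\varphi$ lie in a compact subset of $(0,\infty)$, and their ratio is $2e^{-\beta S}$. Hence $\partial_\xi S\ge c$ whenever $\beta|S|\le\frac12\log2$. Integrating from $\zeta$ to $\zeta+\iota w$, and using that $w\le w_0$ and that $A$ is small, we get $\iota S(\zeta+\iota w,\tau)\ge cw-A$. Since $g\le\iota s\le g+A$ and $|\partial_As|\le\frac18$,
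\[
g(R)-g(1/R)\ge cw-3A.
\]
Lemma~\ref{lem:barrier}(iii) now gives $\min\{1,cw-3A\}\le CA$. As $A=\delta w\le\delta w_0$, this is false for small $\delta$. The claim is proved.

The function $\zeta$ tends to a limit $\xi_\infty$, with $|\zeta-\xi_\infty|\le Mw$. The claim gives $\cD_\pm(\zeta\pm w,\tau)\le2A$. Let $\lambda=e^{-(1+m\sigma\beta)\xi_\infty}$ and $V_\lambda=IU_\lambda$. By~\eqref{eq:osc} and~\eqref{eq:leaves},
\begin{equation}\label{eq:Vconv}
|V-V_\lambda|\le C(T-t)^\delta\,V_\lambda\le C(T-t)^{1+\delta}\,U_\lambda^m.
\end{equation}
To go back to $u$, take $h=(T-t)^{1+\frac\delta2}$. By~\eqref{eq:BC} and~\eqref{eq:V},
\[
(1-Ch)\frac{V(t)-V(t+h)}h\le u^m(t)\le(1+Ch)\frac{V(t-h)-V(t)}h.
\]
Since $F^m\in\cC$, we have $|\partial_t\log U_\lambda|\le C/(T-t)$. Together with~\eqref{eq:Vconv}, this shows that both difference quotients equal $U_\lambda^m(t)\big(1+O((T-t)^{\delta/2})\big)$, uniformly in $x$. This is~\eqref{eq:convergence}, with $\delta/2$ in place of $\delta$.
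\end{proof}

\begin{corollary}[Uniqueness and extinction rates]\label{cor:unique}
Assume~\eqref{eq:range}.

\noindent\textup{(i)} Suppose that~\eqref{eq:U}, with some exponent $\tilde\beta\in\R$ and some nontrivial profile $0\le\widetilde F\in L^{p^*}(\R^N)$, not necessarily radial, is a very weak solution for $t<T$. Then $\tilde\beta=\beta$ and $\widetilde F=\lambda^{\frac\sigma{1-m}}F(\lambda\,\cdot)$ for some $\lambda>0$.

\noindent\textup{(ii)} For $u$ and $\lambda$ as in Theorem~\ref{thm:main}, and every $1\le q\le\infty$,
\[
\lim_{t\to T}(T-t)^{-\alpha+\frac{N\beta}q}\|u(t)\|_q=\lambda^{\frac N{p^*}-\frac Nq}\|F\|_q.
\]
In particular, the limit of $(T-t)^{-\frac1{1-m}}\|u(t)\|_{p^*}$ does not depend on $u_0$.
\end{corollary}

\begin{proof}
Part (ii) follows at once from~\eqref{eq:convergence}. In (i), the $L^{p^*}$ norm of the solution is a multiple of $(T-t)^{\frac1{1-m}}$, so its extinction time is $T$. Part (ii) with $q=\infty$ gives $\tilde\beta=\beta$, and then~\eqref{eq:convergence} identifies $\widetilde F$.
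\end{proof}

\begin{remark}\label{rem:range}
For $m\le m_s$, no family $U_\lambda$ with a positive continuous profile vanishing at infinity satisfies~\eqref{eq:convergence} for all data. Indeed, applying~\eqref{eq:convergence} to a solution and to its translates forces $\beta>0$. This is false for the explicit solutions that exist when $m=m_s$. Moreover, the argument of Berryman and Holland~\cite{BH} shows that $\|u(t)\|_{1+m}^{1-m}$ is convex in $t$, hence $O(T-t)$. For~\eqref{eq:U} this quantity is a multiple of $(T-t)^{1+\beta\theta/(1+m)}$, and $\theta<0$ when $m<m_s$.
\end{remark}

\begin{remark}
We have not determined the best value of $\delta$ in~\eqref{eq:convergence}. Neither do we know whether an anomalous solution exists for $0<m<m_s$. Its tail $|x|^{-\nu/m}$ would decay faster than the kernel, and Lemma~\ref{lem:kernel}(i) would fail for large $r_2$. That range therefore calls for a different argument.
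\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix

\section{Monotonicity at the initial time}

We verify the fact used in Lemma~\ref{lem:monotone}. Let $v_0=\jp x^{-\nu}$ and $V_0=I\jp x^{-N-4\kappa}$. We must show that $PG=-DV_0/v_0$ is nondecreasing, and that $(\nu-P)G=(\nu V_0+DV_0)/v_0$ is nonincreasing.

Put $h=\frac\nu2+2\kappa$, and note that $h<\frac N2$ because $m>m_s$. By~\cite{DKK} and Euler's integral formula,
\[
V_0=c\;{}_2F_1\big(h,\tfrac\nu2;\tfrac N2;-r^2\big)=\int_0^1(1+zr^2)^{-\frac\nu2}\,d\varpi(z),\qquad d\varpi=c\,z^{h-1}(1-z)^{\frac N2-h-1}\,dz.
\]
Therefore
\[
-\frac{DV_0}{v_0}=\nu\int_0^1\frac{zr^2}{1+zr^2}\left(\frac{1+r^2}{1+zr^2}\right)^{\frac\nu2}d\varpi(z),
\]
and the integrand increases with $r$. Next, by Pfaff's transformation,
\[
\frac{\nu V_0+DV_0}{v_0}=\nu\jp r^\nu\int_0^1(1+zr^2)^{-\frac\nu2-1}\,d\varpi(z)=c\,\jp r^{-4\kappa}\,{}_2F_1\Big(h,\frac\sigma2-1;\frac N2;\frac{r^2}{1+r^2}\Big).
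\]
The integral shows that the last hypergeometric function is positive. Since $-1<\frac\sigma2-1<0$, all its Taylor coefficients after the first are negative. So it decreases with $r$, and so does the whole expression.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
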